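\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{exmple}[thrm]{Example}
\newtheorem{rmk}[thrm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\mob}{mob}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}

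\title{Exact mobility counts and the rigidity of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lehmann and Xiao proved that the mobility of a curve class on an $n$-fold agrees with its volume up to a factor $n!$, and that the two are equal if complete intersections are asymptotically optimal for passing through general points. We prove an exact form of this optimality in every codimension. If $X$ is simply connected, $A$ is ample, $2\le c\le n-1$ and $m\gg0$, then cycles of class $(mA)^c$ pass through at most $h^0(mA)-c$ general points, and only complete intersections come close to this number. On an arbitrary $X$ the count is $h^0(mA)+O(1)$, and the optimal cycles are zero schemes of sections of twisted flat bundles. We also show that the asymptotically optimal families in any big curve class are complete intersections in its positive part, up to a negligible error.
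\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a smooth complex projective variety of dimension $n$. The members of a complete linear series $|L|$ can be made to pass through exactly $h^0(L)-1$ general points of $X$. Following a suggestion in \cite{DELV}, Lehmann used such point counts as a substitute for $h^0$ in higher codimension.

\begin{defn}(see \cite{Leh})
The mobility count of a family of effective $k$-cycles on $X$ is the largest $b$ such that $b$ general points of $X$ lie on a member of the family. For an integral class $\alpha\in N_k(X)$, let $\mc(\alpha)$ be the largest mobility count of a family of class $\alpha$. The mobility of $\alpha$ is
\[
\mob(\alpha)=\limsup_{m\to\infty}\frac{\mc(m\alpha)}{m^{n/(n-k)}/n!}.
\]
\end{defn}

For curves there is also a volume function defined by intersection numbers.

\begin{defn}(see \cite{Xiao})
The volume of a pseudo-effective curve class $\alpha$ is
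\[
\widehat{\vol}(\alpha)=\inf_{A\textrm{ ample}}\left(\frac{A\cdot\alpha}{(A^n)^{1/n}}\right)^{n/(n-1)}.
\]
\end{defn}

The main theorem of Lehmann and Xiao \cite[Theorem 1.3]{LX} gives $\widehat{\vol}\le\mob\le n!\,\widehat{\vol}$ for curve classes. It gives $\mob=\widehat{\vol}$ under the conjecture that $\mob(A^{n-1})=A^n$ for ample $A$ (\cite[Conjecture 1.4]{LX}, \cite[Question 7.1]{Leh}). They read this as evidence that the best curves for passing through general points are complete intersections.

That conjecture concerns the leading term of the mobility count. Our main theorem computes the count itself, in every intermediate codimension, and identifies the families which achieve it. A vector bundle is \emph{numerically flat} if it has a filtration whose factors are unitary flat bundles (see \cite{DPS}). We write $\alpha\preceq\beta$ if $\beta-\alpha$ is pseudo-effective.

\begin{thrm}\label{main}
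Let $X$ be a smooth projective variety of dimension $n$, let $A$ be an ample divisor, and let $2\le c\le n-1$. There are constants $C,\epsilon>0$ such that the following hold for all sufficiently large $m$.
\begin{enumerate}
\item $h^0(mA)-c\le\mc((mA)^c)\le h^0(mA)+C$.
\item Suppose that a family of effective cycles of class $\alpha\preceq(mA)^c$ has mobility count at least $h^0(mA)-\epsilon m^{n-c}$. Then its general member is integral, and is the zero scheme of a section of $E\otimes\cO_X(mA)$ for a numerically flat bundle $E$ of rank $c$.
\item If $X$ is simply connected, then $\mc((mA)^c)=h^0(mA)-c$, and the general member of a family as in (2) is a complete intersection of $c$ members of $|mA|$.
\end{enumerate}
\end{thrm}

\begin{exmple}
Perrin \cite{Per} conjectured that the optimal curves through general points of $\PP^3$ are complete intersections of two surfaces of equal degree. Theorem \ref{main} gives a statement of this kind for all $n$ and $c$. For $m\gg0$, the least degree of a codimension $c$ cycle through $\binom{m+n}{n}-c$ general points of $\PP^n$ is exactly $m^c$. The only such cycle of degree $m^c$ is the intersection of the degree $m$ hypersurfaces through the points.
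\end{exmple}

The exponent $n-c$ in part (2) is optimal, and the assumption that $m$ is large cannot be removed; see Example \ref{sharp}.

\subsection{Arbitrary curve classes}

By \cite{LXconv}, a big curve class has a unique Zariski decomposition $\alpha=B^{n-1}+\gamma$ with $B$ big and nef, $\gamma$ pseudo-effective and $B\cdot\gamma=0$, and then $\widehat{\vol}(\alpha)=B^n$. Our estimates make the conditional part of \cite[Theorem 1.3]{LX} unconditional. They also show that every asymptotically optimal family exhibits this decomposition geometrically.

\begin{thrm}\label{curves}
Let $\alpha=B^{n-1}+\gamma$ be the Zariski decomposition of a big integral curve class. Then $\mob(\alpha)=\widehat{\vol}(\alpha)$. Moreover, suppose that for infinitely many $m$ we are given a family of class $m\alpha$ with mobility count $(1+o(1))\widehat{\vol}(m\alpha)/n!$. Then there are ample divisors $L_m$, and a component $Z_m$ of the general member of each family, such that:
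\begin{enumerate}
\item $m^{-1/(n-1)}L_m\to B$ and $m^{-1}[Z_m]\to B^{n-1}$;
\item $Z_m$ is a component of an intersection of $n-1$ members of $|L_m|$.
\end{enumerate}
\end{thrm}

\subsection{Normal sheaves and Frobenius}

A subvariety which moves through many general points has a normal sheaf with many sections. This observation underlies \cite{Per}, and is used in \cite{CLM} to bound the genus of connecting curves. We bound the number of sections in terms of the slopes of the normal sheaf, by reducing modulo $p$ and passing to a Frobenius thickening. The closest earlier estimate is due to Fedorov \cite[Proposition 5.1]{Fed}, who treats powers of $\cO(1)$ on Frobenius thickenings of smooth subvarieties of projective space and uses the result to produce equations. Our Proposition \ref{frob} is a version for singular subvarieties and sheaves of any rank.

Two further steps lead to exact answers. First, we extract an inequality in characteristic $0$ whose first \emph{two} terms are sharp on every $X$. Second, we show that the equations of a nearly optimal cycle assemble into a rank $c$ sheaf which lies in a bounded family, independent of $m$.

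\subsection{Outline of paper}

Section \ref{prelim} collects background on semistable sheaves and normal sheaves. Section \ref{sec frob} proves the estimates coming from Frobenius, and Section \ref{sec growth} proves a growth estimate for sections of a sheaf on $X$. In Section \ref{sec eq} we construct the sheaf of equations. Theorem \ref{main} is proved in Section \ref{sec main} and Theorem \ref{curves} in Section \ref{sec curves}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}

We fix $0<k<n$, put $c=n-k$, and fix a very ample divisor $H$ on $X$. We use the following conventions:
\begin{itemize}
\item $\cF(t)=\cF\otimes\cO(tH)$, and $x_+=\max\{x,0\}$.
\item Unless stated otherwise, $C$ and the constants in $O(\cdot)$ depend only on $X$ and the fixed polarizations. The value of $C$ may change from line to line.
\item On a normal projective variety of dimension $l$ mapping finitely to $X$, the slope of a torsion-free sheaf is $\mu(\cF)=c_1(\cF)\cdot H^{l-1}/(\rk\cF\cdot H^l)$. Thus $\mu(\cF(t))=\mu(\cF)+t$. The \emph{slopes} of $\cF$ are those of its Harder--Narasimhan factors, repeated according to rank.
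\item We set
\[
a=\frac{n+1}{2},\qquad \kappa=\frac{K_X\cdot H^{n-1}}{2H^n},\qquad P(t)=\frac{H^n}{n!}(t-\kappa)^n .
\]
By Riemann--Roch, $h^0(tH)=P(t)+O(t^{n-2})$.
\end{itemize}
If $D$ is a divisor and $jH\pm D$ are ample, every pseudo-effective $k$-cycle class $\gamma$ satisfies
\begin{equation}\label{psef}
|D\cdot H^{k-1}\cdot\gamma|\le j\,H^k\cdot\gamma .
\end{equation}

Families of cycles have an irreducible base. The mobility count is unchanged by shrinking the base or by a dominant base change. We may therefore assume that each component of a family has integral members. The mobility count is then at most the sum of the counts of the components \cite[Section 4]{Leh}.

\subsection{Semistable sheaves and positivity}

We will use the following results. Semistability always refers to slope.
\begin{enumerate}
\item[(R1)] A semistable sheaf on a normal complex projective variety stays semistable on a general complete intersection curve of sufficiently high degree \cite[Theorem 7.1.1]{HL}.
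\item[(R2)] If $\cF$ is semistable on $X$ of rank at most $n$, its restriction to a general complete intersection curve of members of $|H|$ has all slopes within $C$ of $\mu(\cF)$ \cite[Section 3.1]{HL}.
\item[(R3)] On a smooth complex projective curve, a $\mathbb{Q}$-twisted bundle is ample if and only if its slopes are positive \cite[Section 6.4]{Laz}. On a smooth projective curve in any characteristic, tensor products of ample bundles are ample \cite{Bar}. The latter extends to $\mathbb{Q}$-twists by passing to a finite cover.
\item[(R4)] The semistable reflexive sheaves on $X$ of given rank and slope, whose Hilbert polynomial has its coefficient of $t^{n-2}$ bounded below by a given constant, form a bounded family \cite[Theorem 4.4]{Lan}.
\item[(R5)] A semistable reflexive sheaf $E$ on $X$ with $c_1(E)\equiv0$ satisfies Bogomolov's inequality $\ch_2(E)\cdot H^{n-2}\le0$. If equality holds, then $E$ is a numerically flat vector bundle \cite[Theorems 1 and 2]{Sim}.
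\item[(R6)] Let $v$ be a section of a rank $c$ bundle $\cE$ on a projective variety of dimension $n\ge c$. Then $c_c(\cE)$ is a sum of contributions from the components of the normal cone to the zero scheme of $v$. A generically reduced component $Z$ of codimension $c$ contributes $[Z]$. All contributions are effective if $\cE$ is globally generated. They have positive degree if $\cE\otimes M^{-1}$ is globally generated for an ample $M$ \cite[Theorem 12.1 and Section 14.1]{Ful}.
\end{enumerate}

\subsection{The normal sheaf}\label{normal}

Let $Z\subset X$ be an integral subvariety of dimension $k$. Let $Y$ be its normalization and $f:Y\to X$ the induced map. The \emph{normal sheaf} $N$ is the reflexive sheaf on $Y$ which agrees in codimension one with $f^*T_X/T_Y$ modulo torsion. We denote its slopes by $\sigma=\sigma_1\le\dots\le\sigma_c$ and put
\[
d=H^k\cdot Z,\qquad \kappa_Z=\frac{K_X\cdot H^{k-1}\cdot Z}{2d}.
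\]
By \eqref{psef} we have $|\kappa_Z|\le C$. The next lemma is standard; compare \cite[Section 1]{CLM}.

\begin{lem}\label{ks}
Suppose that $Z=Z_w$ is a general member of a family of integral subvarieties with base $W$ and mobility count $b\ge1$. Then the Kodaira--Spencer map $T_wW\to H^0(Y,N)$ has rank at least $cb$. Every torsion-free quotient $Q$ of $N$ has $h^0(Q)\ge b\rk Q$, and $\sigma\ge0$.
\end{lem}

\begin{proof}
Normalize the total space of the family, so that the fiber over $w$ is $Y$. Lifting a tangent vector to $W$ locally along the smooth locus of $Y$ and mapping it to $X$ defines a section of $N$. The $b$-fold fiber power of the family dominates $X^b$. By generic smoothness, $T_wW$ surjects onto the direct sum of the fibers of $N$ at $b$ general points. This gives the first two assertions. It also shows that every quotient of $N$ is generically globally generated, and so has non-negative slope.
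\end{proof}

Given finitely many torsion-free sheaves on $Y$, including $N$, we choose a smooth open set $Y^\circ\subset Y$ with complement of codimension at least two. We require that these sheaves and their Harder--Narasimhan factors are locally free on $Y^\circ$, and that $f^*T_X\to N$ is surjective there. By (R1) there is a smooth projective curve $\Gamma\subset Y^\circ$, cut out by $k-1$ members of some $|eH|$ on $Y$, on which the factors stay semistable. If $k=1$ we take $\Gamma=Y$.

\begin{lem}\label{count}
Let $G$ be a vector bundle on $Y^\circ$ such that every line subbundle of $G|_\Gamma$ has slope at most $\tau$. Then $h^0(Y^\circ,G)=0$ if $\tau<0$, and in all cases
\[
h^0(Y^\circ,G)\le\rk G\cdot\frac{d}{k!}(\tau+ke)_+^k .
\]
This holds in any characteristic.
\end{lem}

\begin{proof}
Filter sections by their order of vanishing along $\Gamma$. This gives $h^0(Y^\circ,G)\le\sum_I h^0(\Gamma,G(-|I|e))$, where $I$ runs over $\mathbb{N}^{k-1}$. Put $j=\lfloor\tau/e\rfloor$. The terms with $|I|>j$ vanish. If $|I|\le j$, a non-zero section of $G(-|I|e)|_\Gamma$ cannot vanish on a divisor of degree $(j+1-|I|)e^kd$. So for $j\ge0$ the sum is at most
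\[
\rk G\cdot e^kd\sum_I(j+1-|I|)_+=\rk G\cdot e^kd\binom{j+k}{k}. \qedhere
\]
\end{proof}

The following count on the formal neighborhood goes back to Hartshorne \cite{Har}; see also \cite{Bost}.

\begin{lem}\label{halphen}
If a non-zero section of a line bundle numerically equivalent to $tH$ vanishes to order exactly $j$ along $Z$, then $t\ge j\sigma$. If $\sigma\ge0$, then $\sigma^cH^n\le d$.
\end{lem}

\begin{proof}
The $j$-th derivative of such a section is a non-zero section over $Y^\circ$ of the corresponding twist of $\Sym^jN^*$. On $\Gamma$ this bundle has slopes at most $t-j\sigma$, which proves the first assertion. For $\sigma>0$, Lemma \ref{count} now gives
\[
h^0(X,tH)\le\sum_{j\le t/\sigma}\binom{j+c-1}{c-1}\frac{d}{k!}(t-j\sigma+ke)^k=\frac{d\,t^n}{n!\,\sigma^c}+o(t^n).
\]
Let $t\to\infty$.
\end{proof}

\section{Frobenius thickenings and point counts}\label{sec frob}

We keep the notation of Section \ref{normal}, and define
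\[
\Psi(t)=\frac{d}{k!}\int_{[0,1]^c}\Big(t-\sum_i\sigma_iu_i\Big)_+^k\,du .
\]

Any finite collection of our data can be spread out over a finitely generated subring of $\CC$. A \emph{general reduction} is a geometric fiber over a closed point of a sufficiently small dense open subset of its spectrum. In particular its characteristic $p$ is odd and as large as we like. We use the same letters for an object and its reduction. In statements about reductions, $Z$ is fixed and $o(1)$ denotes a quantity made arbitrarily small by shrinking the open subset.

Let $F$ be the absolute Frobenius. On a general reduction of $X$ we consider the rank $p^n$ bundle
\[
\cV=F_*\cO_X(a(p-1)H),\qquad\textrm{with dual}\qquad \cV^*=F_*\cO_X((1-p)(K_X+aH)).
\]
Fix an integer $q>n$ such that $(q-n-a)H-K_X$ is ample. By the projection formula and relative Serre vanishing, $\cV(q)$ and $\cV^*(q)$ are $0$-regular on a general reduction. Hence they are globally generated.

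\begin{prop}\label{frob}
Let $Q$ be a torsion-free sheaf on $Y$ with slopes at most $\tau$. On a general reduction,
\[
h^0(Y^\circ,Q\otimes f^*\cV)\le\big(\rk Q\cdot\Psi(\tau+a)+o(1)\big)p^n .
\]
\end{prop}

\begin{proof}
Locally, after trivializing $H$ on $X$, a section has the form $w=\sum v_\lambda\otimes g_\lambda$ with $v_\lambda\in Q$ and $g_\lambda\in\cO_X$. Put $\ev(w)=\sum f^*g_\lambda\cdot F^*v_\lambda\in F^*Q$. Vector fields on $X$ kill $p$-th powers, so they act on $w$ by differentiating the $g_\lambda$.

Let $W^j$ be the space of global sections all of whose derivatives of order less than $j$ are killed by $\ev$. For $w\in W^j$, the Leibniz rule shows that $\ev(\partial_1\cdots\partial_jw)$ is symmetric and $\cO_X$-multilinear in the $\partial_i$, and compatible with changes of trivialization. It therefore defines a regular section of
\[
F^*Q\otimes(f^*\Omega_X)^{\otimes j}(a(p-1))
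\]
on all of $Y^\circ$. This section vanishes exactly when $w\in W^{j+1}$.

On a dense open set, $f$ is an embedding with image $\{y_1=\dots=y_c=0\}$ in local coordinates. There $f^*\cV\cong\cO_X/(y_1^p,\dots,y_c^p)$, and $W^\bullet$ is induced by the $(y)$-adic filtration. Hence $W^j=0$ for $j>c(p-1)$. Also, the tensor above takes values in the truncated symmetric power $\overline{S}{}^jN^*$. Here $\overline{S}{}^jG\subset G^{\otimes j}$ is the image of the symmetrization map; it is a subbundle, with a local basis indexed by the monomials of degree $j$ whose exponents are all less than $p$. Lying in a subbundle is a closed condition, so we get Frobenius-semilinear injections
\[
W^j/W^{j+1}\hookrightarrow H^0\big(Y^\circ,F^*Q\otimes\overline{S}{}^jN^*(a(p-1))\big).
\]

Let $N_l$ be the Harder--Narasimhan factors of $N$ in characteristic $0$. Then $\overline{S}{}^jN^*$ has a filtration with factors $\bigotimes_l\overline{S}{}^{j_l}N_l^*$, where $\sum j_l=j$. Choose rational numbers $\tau'>\tau$ and $\epsilon>0$. By (R3), the $\mathbb{Q}$-twisted bundles $Q^*\langle\tau'H\rangle$ and $N_l\langle(\epsilon-\mu(N_l))H\rangle$ are ample on $\Gamma$. They remain ample on a general reduction. Finite pullbacks and tensor products preserve ampleness, so every line subbundle of $F^*Q\otimes\bigotimes_l(N_l^*)^{\otimes j_l}$ on $\Gamma$ has slope at most $p\tau'-\sum j_l(\mu(N_l)-\epsilon)$. Lemma \ref{count} bounds $\dim W^0$ by
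\[
\rk Q\cdot\frac{d}{k!}\sum_{0\le e_1,\dots,e_c<p}\Big(p\tau'+a(p-1)-\sum_ie_i(\sigma_i-\epsilon)+ke\Big)_+^k .
\]
After division by $p^n$ this is a Riemann sum. Let $p\to\infty$, and then let $\tau'\to\tau$ and $\epsilon\to0$.
\end{proof}

We now return to characteristic $0$. In the next statement it is essential that the mean of $\xi$ is known exactly.

\begin{prop}\label{mean}
There is a real random variable $\xi$, depending on $Z$, with $\mathbb{E}\,\xi=-\kappa_Z$ and $\mathbb{E}|\xi|^n\le C$, such that every reflexive sheaf $Q$ on $Y$ with slopes at most $\tau$ satisfies
\[
h^0(Y,Q)\le\rk Q\cdot\mathbb{E}\,\Psi(\tau+\xi).
\]
\end{prop}

\begin{proof}
For a divisor $D$ on $X$ put $h(D)=h^0(Y,Q\otimes f^*\cO(D))/\rk Q$. Two general sections of $H$ give exact sequences $0\to Q(j-1)\to Q(j)^{\oplus2}\to Q(j+1)$, so $j\mapsto h(jH)$ is convex.

Let $\pi:X\to\PP^n$ be a general linear projection, with ramification divisor $R\sim K_X+2aH$. This divisor is the pullback of a general Schubert divisor under the Gauss map. By Kleiman's transversality theorem, $R$ does not contain $Z$, and both $R$ and $f^*R$ are reduced. We claim that
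\begin{equation}\label{gain}
h(0)+\tfrac12\big(h(-qH)-h(-qH-R)\big)\le\Psi(\tau+a).
\end{equation}

Pass to a general reduction. Put $\cV_0=\pi^*F_*\cO_{\PP^n}(a(p-1))$. The natural map $\cV_0\to\cV$ is an isomorphism away from $R$. Sorting monomials by their exponents modulo $p$ gives $\cV_0=\bigoplus_I\cO(l_IH)$, where $I\in\{0,\dots,p-1\}^{n+1}$ and $l_I\in\mathbb{Z}$ satisfy $|I|+pl_I=a(p-1)$. We have $|l_I|\le a$, and replacing each entry $i$ of $I$ by $p-1-i$ changes the sign of $l_I$. Spreading out bases of the spaces $H^0(Q(l))$ with $|l|\le a$ and using convexity, we get
\[
h^0(Y^\circ,Q\otimes f^*\cV_0)\ge p^n\rk Q\cdot h(0).
\]

We find more sections along $R$. At a general point of each component of $R$, the map $\pi$ has the form $(z_1^2,z_2,\dots,z_n)$ in formal coordinates. The fiber of $\cV$ there has as a basis the monomials in the $z_i$ with exponents less than $p$. The image of $\cV_0$ is spanned by those with an even exponent of $z_1$. By semicontinuity, $\cV_0\to\cV$ has corank at least $r=p^{n-1}(p-1)/2$ at every point of $R$. As $\cV(q)$ is globally generated, it has sections $g_1,\dots,g_r$ which are linearly independent modulo $\cV_0(q)$ in the fiber at each generic point of $f^*R$.

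Let $U$ be the reduction of a complement to $H^0(Q(-qH-R))$ in $H^0(Q(-qH))$. No non-zero element of $U$ vanishes on $f^*R$. The map
\begin{gather*}
H^0(Y^\circ,Q\otimes f^*\cV_0)\oplus U^{\oplus r}\to H^0(Y^\circ,Q\otimes f^*\cV),\\
(w,u_1,\dots,u_r)\mapsto w+\sum u_i\otimes g_i,
\end{gather*}
is injective. Indeed, restricting an element of the kernel to the generic points of $f^*R$ gives $u_i=0$, and then $w=0$ since $Z\not\subset R$. As $r/p^n\to1/2$, Proposition \ref{frob} gives \eqref{gain}.

By convexity $h(-qH)\ge2h(0)-h(qH)$. Substituting in \eqref{gain} yields
\begin{equation}\label{walk}
h(0)\le\tfrac12\Psi(\tau+a)+\tfrac14h(qH)+\tfrac14h(-qH-R).
\end{equation}
This applies to every twist of $Q$, so we can iterate it. After $j$ iterations the remaining $h$-terms sum to at most $2^{-j}h(jqH)$, which tends to $0$.

The slope of $f^*\cO(R)$ is $\rho=2\kappa_Z+2a$. Consider the walk on $\mathbb{R}$ which starts at $a$ and at each stage stops with probability $1/2$, moves by $q$ with probability $1/4$, and moves by $-q-\rho$ with probability $1/4$. Let $\xi$ be its final position. The iteration gives $h(0)\le\mathbb{E}\,\Psi(\tau+\xi)$. The expected number of moves is $1$, so $\mathbb{E}\,\xi=a-\rho/2=-\kappa_Z$. The moments of $\xi$ are bounded because $|\rho|\le C$.
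\end{proof}

\begin{cor}\label{first}
In the situation of Lemma \ref{ks},
\begin{equation}\label{irr}
b\le d\left(\frac{\sigma^k}{n!}+C(1+\sigma)^{k-1}\right)\qquad\textrm{and}\qquad0\le\sigma\le(d/H^n)^{1/c}.
\end{equation}
Any family of effective $k$-cycles of degree $d=s^cH^n$ has mobility count at most $H^ns^n/n!+Cs^{n-1}$, and in particular at most $Cd^{n/c}$.
\end{cor}

\begin{proof}
Apply Lemma \ref{ks} and Proposition \ref{mean} to the double dual of the Harder--Narasimhan quotient of $N$ of slope $\sigma$. We obtain
\[
b\le\frac{d}{k!}\,\mathbb{E}\int_{[0,1]^c}\Big(\sigma\big(1-\textstyle\sum u_i\big)_++|\xi|\Big)^k du .
\]
Since $\int(1-\sum u_i)_+^k\,du=k!/n!$, this gives the bound on $b$. The bounds on $\sigma$ come from Lemmas \ref{ks} and \ref{halphen}. For the last assertion, sum over the components with positive mobility count; each of them has $\sigma\le s$.
\end{proof}

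\begin{cor}\label{second}
Let $s\ge1$, and suppose that $d\le s^cH^n$ and $\sigma\ge s/2$. If $Q$ is reflexive with slopes at most $\tau$, where $0\le\tau\le2\sigma$, then
\[
\frac{h^0(Y,Q)}{\rk Q}\le\frac{d}{n!\,\sigma^c}\Big((\tau-\kappa_Z)^n-c\,(\tau-\sigma-\kappa_Z)_+^n\Big)+O(s^{n-2}).
\]
\end{cor}

\begin{proof}
Replacing every $\sigma_i$ by $\sigma$ and integrating gives
\[
\Psi(t)\le\Psi_0(t):=\frac{d}{n!\,\sigma^c}\sum_{j=0}^c(-1)^j\binom cj(t-j\sigma)_+^n .
\]
We have $\sigma\le s$ and $\Psi_0''(t)=O(|t|^{n-2})$. Taylor's formula about the mean gives $\mathbb{E}\,\Psi_0(\tau+\xi)=\Psi_0(\tau-\kappa_Z)+O(s^{n-2})$. Dropping the terms with $j\ge2$, and the positive part in the term with $j=0$, changes this by $O(1)$.
\end{proof}

\section{Growth of sections}\label{sec growth}

Let $\cF$ be a torsion-free sheaf on $X$ with slopes $\mu_i$. We measure its shortage of sections by
\[
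\Delta_\cF(u)=\sum_iP(u+\mu_i)-h^0(X,\cF(u)).
\]
We will need to control $\Delta_\cF$ without any bound on the regularity of $\cF$.

\begin{prop}\label{growth}
Fix $\lambda\ge1$. There is a constant $C$, depending also on $\lambda$, with the following property. Let $t\ge C$ be an integer and let $\cF$ be torsion-free of rank at most $n$, with slopes in $[-t,\lambda t]$. Then for all integers $u\ge2t$:
\begin{enumerate}
\item $\Delta_\cF(u)\ge-Cu^{n-2}$.
\item If $\cF(2t)$ is globally generated outside a set of codimension two, then
\[
\Delta_\cF(u)\le C\left(1+\frac{\Delta_\cF(2t)_+}{t^{n-2}}\right)u^{n-2}.
\]
\end{enumerate}
\end{prop}

We use a weak form of Green's hyperplane restriction theorem \cite{Gre}.

\begin{lem}\label{green}
Let $T$ be a finitely generated graded module over $S=\CC[x_0,\dots,x_i]$, $i\ge1$, generated in degrees at most $j-l$, where $l\ge0$. For a general linear form $x$ we have $\dim(T/xT)_j\le\frac{i}{l+i}\dim T_j$.
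\end{lem}

\begin{proof}
By filtering $T$ and shifting degrees, it suffices to treat $T=S/J$ and $j=l$. Give $S_l$ a Hermitian metric invariant under the unitary group. Let $\Pi$ and $\Pi_x$ be the orthogonal projections onto $J_l^\perp$ and $(xS_{l-1})^\perp$. The intersection of these subspaces has dimension $\dim(T/xT)_l$, so this number is at most $\operatorname{tr}(\Pi\Pi_x)$. By Schur's lemma the average of $\Pi_x$ over unit vectors $x$ is the scalar $i/(l+i)$. So the inequality holds for some $x$, and hence for general $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
Choose general sections $x_0,\dots,x_n$ of $H$, defining a finite map $\pi:X\to\PP^n$. Let $\ell$ be the line $x_2=\dots=x_n=0$, and let $X_1=\pi^{-1}(\ell)$. Put $\chi_i(j)=H^n(j+\mu_i-\kappa-\frac{n-1}2)$. By (R2), the $j$-th twist of a Harder--Narasimhan factor of slope $\mu_i$ has $H^1=0$ on $X_1$ if $j+\mu_i>C$. It has $H^0=0$ if $j+\mu_i<-C$, and boundedly many sections in between. The factors of the first kind form a subsheaf of $\cF$ and those of the second kind form a quotient. So Riemann--Roch on $X_1$ gives
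\begin{equation}\label{curve}
\sum_{j\in\mathbb{Z}}\Big|h^0(X_1,\cF(j))-\sum_i\chi_i(j)_+\Big|\le C .
\end{equation}

Consider the graded module
\[
\Lambda=\Big(\bigoplus_jH^0(X_1,\cF(j))\Big)\otimes\CC[x_2,\dots,x_n]
\]
over $S=\CC[x_0,\dots,x_n]$. It is free, because the pushforward of $\cF|_{X_1}$ to $\ell$ splits. By the vanishing of $H^1$ above it is generated in degrees at most $t+C$. From \eqref{curve}, for $u\ge2t$,
\begin{align*}
\dim\Lambda_u&=\sum_{l\ge0}\binom{l+n-2}{n-2}h^0(X_1,\cF(u-l))\\
&=\sum_iP(u+\mu_i)+O(u^{n-2}).
\end{align*}
The initial forms along $X_1$ of the sections of the sheaves $\cF(u)$ span a graded submodule $\Lambda'\subset\Lambda$ with $\dim\Lambda'_u=h^0(\cF(u))$. Hence
\begin{equation}\label{defect}
\Delta_\cF(u)=\dim(\Lambda/\Lambda')_u+O(u^{n-2}),
\end{equation}
which proves (1).

For (2), put $\beta=\dim(\Lambda/\Lambda')_{2t}/t^{n-2}$, so that $\beta\le Ct^2$. By \eqref{defect} it suffices to show that $\dim(\Lambda/\Lambda')_u\le C\beta u^{n-2}$. Choose $q'\ge0$ such that $\cO_X$ is $q'$-regular, and put $t'=2t+q'$. Since $\Lambda$ is generated in degrees at most $2t$, the desired bound holds for $2t\le u\le t'$.

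Let $T=\Lambda/S\Lambda'_{t'}$. It surjects onto $\Lambda/\Lambda'$ and agrees with it in degree $t'$. Since $\pi_*\cO_X(q')$ is globally generated, the sections of $\cF(t')$ generate $\pi_*\cF(t')$ along $\ell$. So the support of $T$ in $\PP^n$ misses $\ell$, and has codimension at least two. Let $T^{(i)}$ be the quotient of $T$ by $n-i$ general linear forms. By Lemma \ref{green},
\[
\dim T^{(i)}_{t'}\le C\beta t^{i-2}\qquad(1\le i\le n).
\]

The module $T^{(1)}$ has finite length over a polynomial ring in two variables, with generators and relations in degrees at most $t'$. Let $b_l$ be the degrees of its second syzygies. The free resolution gives $\dim T^{(1)}_j=\sum_l(b_l-1-j)_+$ for $j\ge t'$. This decreases strictly until it vanishes, so
\[
\sum_{j\ge t'}\dim T^{(1)}_j\le(C\beta/t)^2\le C\beta .
\]
Finally, $\dim T^{(i)}_u\le\dim T^{(i)}_{t'}+\sum_{t'<j\le u}\dim T^{(i-1)}_j$. By induction, $\dim T^{(i)}_u\le C\beta u^{i-2}$ for $2\le i\le n$ and $u\ge t'$. The case $i=n$ is the required bound.
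\end{proof}

\section{Equations of nearly optimal cycles}\label{sec eq}

In this section and the next we assume $2\le c\le n-1$. We take $H$ to be a multiple of $A$ and write $L=\cO_X(mA)\equiv sH$, where $s$ is large. We consider a family of class $\alpha\preceq L^c$ with mobility count
\begin{equation}\label{hyp}
b\ge h^0(L)-s^{n-2}=P(s)-O(s^{n-2}).
\end{equation}
Let $Z$ be a component of largest degree of the general member, and let $b'$ be the mobility count of the family in which $Z$ moves. We use the notation of Section \ref{normal} for $Z$, and define the non-negative integer $\delta=L^c\cdot H^k-d$. All constants are independent of the family.

\begin{lem}\label{near}
We have $b\le b'+C\delta^{n/c}$, and
\[
\delta=O(s^{c-2}),\qquad0\le s-\sigma=O(1/s),\qquad\kappa_Z=\kappa+O(1/s).
\]
\end{lem}

\begin{proof}
The rest of the cycle has degree at most $\delta$, so the first inequality follows from Corollary \ref{first}. Summing \eqref{irr} over the components gives
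\[
b\le s^cH^n\left(\frac{(d/H^n)^{k/c}}{n!}+Cs^{k-1}\right).
\]
With \eqref{hyp} this shows that $\delta=O(s^{c-1})$. Applying \eqref{psef} to $L^c-[Z]$ gives $\kappa_Z=\kappa+O(1/s)$. Also $b'\ge H^ns^n/n!-O(s^{n-1})$, so \eqref{irr} gives $0\le s-\sigma\le C$.

Now apply Lemma \ref{ks} and Corollary \ref{second} to the double dual of the quotient of $N$ of slope $\sigma$. We get
\begin{align*}
b'&\le\frac{s^cH^n-\delta}{n!}\cdot\frac{(\sigma-\kappa)^n}{\sigma^c}+O(s^{n-2})\\
&=P(s)-\frac{1+o(1)}{n!}\Big(\delta s^k+kH^n(s-\sigma)s^{n-1}\Big)+O(s^{n-2}).
\end{align*}
Since $\delta^{n/c}\le C\delta s^{k-k/c}$, the term $C\delta^{n/c}$ is absorbed when we pass from $b'$ to $b$. By \eqref{hyp}, both $\delta s^k$ and $(s-\sigma)s^{n-1}$ are $O(s^{n-2})$.
\end{proof}

Put $M_u=H^0(X,\cI_Z\otimes L(u))$. The \emph{rank} of a subspace of $M_u$ will mean the rank of the subsheaf of $N^*\otimes f^*L(u)$ generated by the differentials of its elements.

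\begin{lem}\label{equations}
Let $0\le u\le s/2$. Then $\dim M_u\ge cP(u)-O(s^{n-2})$, and a subspace of $M_u$ of rank $r$ has dimension at most $rP(u)+O(s^{n-2})$.
\end{lem}

\begin{proof}
By Lemma \ref{near}, $d/\sigma^c=H^n+O(s^{-2})$. Corollary \ref{second} gives
\[
h^0(Y,f^*L(u))\le P(s+u)-cP(u)+O(s^{n-2}),
\]
while $h^0(X,L(u))=P(s+u)+O(s^{n-2})$. This proves the first assertion. Since $s+u<2\sigma$, the differential is injective on $M_u$ by Lemma \ref{halphen}. A saturated subsheaf of $N^*\otimes f^*L(u)$ has slopes at most $u+s-\sigma=u+O(1/s)$. Applying Corollary \ref{second} to it gives the second assertion.
\end{proof}

Thus the spaces $M_u$ have the dimensions one expects of the sections of a rank $c$ sheaf on $X$. We now construct that sheaf. We say that $v\in H^0(X,E\otimes L)$ \emph{generically defines} $Z$ if, near the generic point of $Z$, the sheaf $E$ is free and the zero scheme of $v$ is $Z$.

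\begin{prop}\label{sheaf}
For $s\gg0$, the variety $Z$ is generically defined by a section of $E\otimes L$, where $E$ is a semistable reflexive sheaf of rank $c$ and slope $0$. The sheaf $E$ lies in a bounded family which is independent of $s$ and $Z$. For each fixed $j\ge0$, $\dim M_j$ is bounded independently of $s$ and $Z$.
\end{prop}

\begin{proof}
Fix an integer $\lambda_0$ with $(c+1)\lambda_0^n>c(\lambda_0+2)^n$ and put $\lambda=(c+1)\lambda_0$. Let $t=\lfloor\theta s\rfloor$, where $\theta$ is a constant to be chosen with $0<(\lambda+2)\theta\le1/3$. We take $s$ large in terms of $\theta$.

\medskip\noindent\emph{Step 1: construction.} By Lemma \ref{equations}, $M_t$ has rank $c$. Choose $G_1,\dots,G_c\in M_t$ whose differentials are independent at the generic point $\eta$ of $Z$. By Lemma \ref{halphen}, no non-zero section of $jH$ with $j<\sigma$ vanishes on $Z$. Differentiating a relation therefore shows:
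\begin{equation}\label{unique}
\textrm{if }\sum g_iG_i=0\textrm{ with }g_i\in H^0(jH)\textrm{ and }j<\sigma,\textrm{ then all }g_i=0 .
\end{equation}

Let $G\in M_{2t}$. By Lemma \ref{equations} and the choice of $\lambda_0$,
\[
h^0(\lambda_0tH)+c\,h^0((\lambda_0+1)tH)>\dim M_{(\lambda_0+2)t}.
\]
So there is a non-trivial relation $gG=\sum g_iG_i$ with $g\in H^0(\lambda_0tH)$. By \eqref{unique} we have $g\ne0$, so $g$ does not vanish on $Z$. Set
\[
\phi(G)=(g_1/g,\dots,g_c/g).
\]
This is a rational section of $\cO(t)^{\oplus c}$ which is regular at $\eta$. Clearing denominators and using \eqref{unique} shows that $\phi$ is well defined and linear. Also $\phi(xG_i)$ is $x$ times the $i$-th basis vector, for every $x\in H^0(tH)$.

Let $\cF(2t)$ be the reflexive hull of the sheaf generated by $\phi(M_{2t})$. Outside codimension two it is generated by $c+1$ general elements of $\phi(M_{2t})$. Multiplying by the product of their denominators, we obtain
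\[
\cO(-t)^{\oplus c}\subset\cF\hookrightarrow\cO((\lambda-1)t)^{\oplus c}.
\]
Thus $\cF$ has rank $c$, its slopes $\mu_i$ lie in $[-t,\lambda t]$, and $\cF_\eta=\cO(-t)_\eta^{\oplus c}$.

The map $(z_i)\mapsto\sum z_iG_i$ sends $\phi(G)$ to $G$. It therefore defines a homomorphism $v:\cF\to\cI_Z\otimes L$. As a section of $\cF^*\otimes L$, it generically defines $Z$. By \eqref{unique}, the induced map $H^0(\cF(u))\to M_u$ is injective for $0\le u\le s/2$. A subsheaf $\cF'\subset\cF$ of rank $r$ spans at most $r$ dimensions in the fiber at $\eta$. So Lemma \ref{equations} gives
\begin{align}
h^0(\cF'(u))&\le rP(u)+O(s^{n-2})\qquad(0\le u\le s/2),\label{upper}\\
h^0(\cF(2t))&\ge cP(2t)-O(s^{n-2}).\label{lower}
\end{align}

\medskip\noindent\emph{Step 2: the slopes vanish.} In this step $C$ is independent of $\theta$. Suppose that the largest slope $\mu$ of $\cF$ is positive, so that $\mu\ge1/(cH^n)$. By \eqref{lower}, $\Delta_\cF(2t)\le C\mu t^{n-1}$ for $s\gg0$. Put $u=\lfloor s/2\rfloor$. Proposition \ref{growth}(2) gives $\Delta_\cF(u)\le C\mu tu^{n-2}$.

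Let $\cF'$ be the first step of the Harder--Narasimhan filtration, of rank $r$ and slope $\mu$. Applying Proposition \ref{growth}(1) to $\cF/\cF'$, we find
\begin{align*}
h^0(\cF'(u))&\ge h^0(\cF(u))-h^0((\cF/\cF')(u))\\
&\ge rP(u+\mu)-C\mu tu^{n-2}.
\end{align*}
With \eqref{upper} this gives $\mu u^{n-1}\le C\mu tu^{n-2}$, which is false once $\theta$ is small enough. We fix such a $\theta$.

Hence all $\mu_i\le0$. By Proposition \ref{growth}(1) and \eqref{lower},
\[
-O(s^{n-2})\le\Delta_\cF(2t)\le\sum_i\big(P(2t+\mu_i)-P(2t)\big)+O(s^{n-2}).
\]
A negative slope is at most $-1/(cH^n)$, and would contribute a negative term of order at least $s^{n-1}$ on the right. So all $\mu_i=0$ and $\Delta_\cF(2t)=O(s^{n-2})$.

\medskip\noindent\emph{Step 3: boundedness.} Proposition \ref{growth}(2) now gives $h^0(\cF(u))\ge cP(u)-Cu^{n-2}$ for all $u\ge2t$. By (R4), $\cF$ lies in a bounded family. So does $E=\cF^*$.

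Finally, let $G\in M_j$ with $0\le j\le2t$, and let $x,x'$ be non-zero sections of $(2t-j)H$. The section $x'\phi(xG)-x\phi(x'G)$ of $\cF(4t-j)$ is killed by $v$, so it is zero. Thus $\phi(xG)/x$ does not depend on $x$, and is a regular section of $\cF(j)$ mapping to $G$. Therefore $\dim M_j\le h^0(\cF(j))$, which is bounded.
\end{proof}

\section{Comparison with complete intersections}\label{sec main}

We can now prove the main theorem. We begin with part (2), restated in the notation of the previous section.

\begin{thrm}\label{rigid}
There is an $\epsilon>0$ with the following property. If $s\gg0$ and a family of class $\alpha\preceq L^c$ has mobility count $b\ge h^0(L)-\epsilon s^k$, then its general member is integral and is the zero scheme of a section of $E\otimes L$, with $E$ numerically flat of rank $c$. Moreover $b\le h^0(L)+C$.
\end{thrm}

\begin{proof}
Since $k\le n-2$, the results of Section \ref{sec eq} apply whenever $\epsilon\le1$. Let $\Sigma$ be a scheme of finite type parametrizing a family of semistable reflexive sheaves of rank $c$ and slope $0$ which includes all those of Proposition \ref{sheaf}. Let $W$ be the base of our family. The set of triples $(w,E,v)$, with $E$ a point of $\Sigma$ and $v$ generically defining $Z_w$, is constructible and dominates $W$. After a dominant base change we may therefore assume that $(E,v)$ varies algebraically with $w$.

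Fix a general $w$ and put $\cE=E\otimes L$. Where $E$ is locally free, the derivative of $v$ is an injective map $dv:N\to f^*\cE$. Differentiate the identity $v_w|_{Z_w}=0$ along the fiber of $W\to\Sigma$, which has codimension at most $\dim\Sigma$. Each derivative $\dot v\in H^0(X,\cE)$ restricts on $Y$ to the image under $-dv$ of the corresponding Kodaira--Spencer class. By Lemma \ref{ks}, these derivatives form a subspace $V\subset H^0(X,\cE)$ with
\begin{equation}\label{lift}
\dim V\ge cb'-\dim\Sigma\ge c\,h^0(L)-c\epsilon s^k-C(\delta^{n/c}+1).
\end{equation}

\medskip\noindent\textbf{Claim 1:} $E$ is a numerically flat vector bundle if $\epsilon$ is small.
\medskip

Let $\nu:X'\to X$ be the universal birational modification on which $E'=\nu^*E/\textrm{torsion}$ is locally free. By boundedness the numerical classes $\nu_*c_i(E')$ take finitely many values, and $\nu_*c_1(E')=c_1(E)$. For $s\gg0$ the bundle $E'\otimes\nu^*L$ is globally generated. By (R6) the class
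\[
\nu_*c_c(E'\otimes\nu^*L)-[Z]=(L^c-[Z])+s^{c-1}c_1(E)\cdot H^{c-1}+O(s^{c-2})
\]
is pseudo-effective. Both it and $L^c-[Z]$ have degree $O(s^{c-2})$. Intersecting with $c_1(E)\cdot H^{k-1}$ and using \eqref{psef} gives $s^{c-1}c_1(E)^2\cdot H^{n-2}=O(s^{c-2})$. So the integer $c_1(E)^2\cdot H^{n-2}$ is zero. Since also $c_1(E)\cdot H^{n-1}=0$, the Hodge index theorem gives $c_1(E)\equiv0$.

By Riemann--Roch and boundedness,
\[
h^0(\cE)=c\,h^0(L)+\frac{\ch_2(E)\cdot H^{n-2}}{(n-2)!}s^{n-2}+O(s^{n-3}).
\]
By Lemma \ref{near}, $\delta^{n/c}+1=o(s^{n-2})$. If $\epsilon<1/(2c(n-2)!)$, then \eqref{lift} gives $\ch_2(E)\cdot H^{n-2}>-1/2$. This number lies in $\frac12\mathbb{Z}$, so the claim follows from (R5).

\medskip
In particular $h^0(\cE)=c\,h^0(L)$. The bundle $f^*\cE$ is semistable of slope $s$ and contains $N$, so $s-O(1/s)\le\sigma_i\le s$ for every $i$. Let $D$ be the codimension of $V$ in $H^0(\cE)$.

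\medskip\noindent\textbf{Claim 2:} $\delta s^k\le C(D+1)$.
\medskip

We estimate $h^0(Y^\circ,N\otimes f^*\cV)$ on a general reduction in two ways. Apply Proposition \ref{frob} to the Harder--Narasimhan factors of $N$, and extend the integral defining $\Psi$ to $[0,\infty)^c$. Up to $o(1)$, this bounds $p^{-n}h^0(Y^\circ,N\otimes f^*\cV)$ from above by
\begin{equation}\label{above}
\frac{d}{n!}\cdot\frac{\sum_i(\sigma_i+a)^n}{\prod_i\sigma_i}\le\frac{cd\,(s+a)^n}{n!\,s^c}=\frac{c\,(s+a)^n}{n!}\Big(H^n-\frac{\delta}{s^c}\Big).
\end{equation}
The inequality holds because, on $[s-1,s]^c$, each logarithmic partial derivative of the left side equals $(n/c-1+O(1/s))/s>0$.

For the lower bound we start from sections on $X$. Since $E$ is bounded and $s\gg0$, the bundle $\cE$ has a left resolution whose first $n+1$ terms are direct sums of positive powers of $\cO(H)$. Pulling back by Frobenius and using Serre vanishing shows that $F^*\cE\otimes\cO(a(p-1)H)$ has no higher cohomology. The Chern classes of $E$ are numerically trivial, so
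\begin{equation}\label{ambient}
h^0(X,\cE\otimes\cV)=\left(\frac{cH^n(s+a)^n}{n!}+o(1)\right)p^n .
\end{equation}

Let $\cT=f^*\cE/N$ on $Y^\circ$. As the cokernel of an injection of bundles of equal rank, it has no embedded points. In characteristic $0$, the map $H^0(\cE)\to H^0(\cT)$ kills $V$, and $H^0(\cE)\otimes H^0(qH)\to H^0(\cE(q))$ is onto for $s\gg0$. So $H^0(\cE(q))\to H^0(\cT(q))$ has rank at most $CD$. Also $E$ embeds in $\cO(j)^{\oplus c}$ for a bounded $j$, so $h^0(\cI_Z\otimes\cE(q))\le C$ by Proposition \ref{sheaf}. Both bounds persist on a general reduction.

Since $\cV^*(q)$ is globally generated, there is an injection $\cV\to\cO(q)^{\oplus p^n}$ which is an isomorphism at the images of the associated points of $\cT$. It induces an injection $\cT\otimes f^*\cV\to\cT(q)^{\oplus p^n}$. Hence
\[
H^0(X,\cE\otimes\cV)\to H^0(Y^\circ,\cT\otimes f^*\cV)
\]
has rank at most $CDp^n$. Its kernel maps to $H^0(Y^\circ,N\otimes f^*\cV)$. The kernel of this second map is $H^0(\cI_Z\otimes\cE\otimes\cV)$, of dimension at most $Cp^n$. Therefore
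\[
h^0(Y^\circ,N\otimes f^*\cV)\ge h^0(X,\cE\otimes\cV)-C(D+1)p^n .
\]
Comparing with \eqref{above} and \eqref{ambient} proves the claim.

\medskip
Claim 2 and \eqref{lift} give $\delta s^k\le C(\epsilon s^k+\delta^{n/c}+1)$, with $C$ independent of $\epsilon$. Since $\delta^{k/c}=o(s^k)$, this forces $\delta<1$ when $\epsilon$ is small and $s$ is large. Thus $\delta=0$, and the general member of the family is $Z$ itself. Now $b=b'$, and \eqref{lift} gives $cb\le c\,h^0(L)+\dim\Sigma$.

Finally, $\cE(-1)$ is globally generated, and $c_c(\cE)\equiv L^c$ has the same degree as $Z$. By (R6) the zero scheme of $v$ has no component other than $Z$. It is therefore a local complete intersection. Being generically reduced, it equals $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{rigid} gives part (2) and the upper bound in part (1).

For the lower bound, let $U\subset H^0(L)$ be a general subspace of dimension $c$. Its base locus $Z$ is smooth and irreducible. The Koszul complex and Kodaira vanishing give $H^0(\cI_Z\otimes L)=U$. So $b=h^0(L)-c$ general points $z_i\in Z$ impose independent conditions on $H^0(L)/U$. The tangent space $\Hom(U,H^0(L)/U)$ to the Grassmannian then surjects onto $\bigoplus_iN_{z_i}=\bigoplus_i\Hom(U,L_{z_i})$. Hence these complete intersections pass through $b$ general points of $X$.

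If $X$ is simply connected, unitary flat bundles are trivial and $H^1(\cO_X)=0$. So every numerically flat bundle is trivial, and the general member of a family as in (2) is the base locus of a $c$-dimensional subspace of $H^0(L)$. If such base loci pass through $b$ general points, then $bn\le c(h^0(L)-c)+bk$. This says that $b\le h^0(L)-c$, which proves (3).
\end{proof}

\begin{exmple}\label{sharp}
On $\PP^n$, consider the complete intersections of degree $m$ hypersurfaces containing a fixed $k$-plane. The residual varieties have degree $m^c-1$. By the argument just given, they pass through $\binom{m+n}{n}-\binom{m+k}{k}-c$ general points. So Theorem \ref{main}(2) fails for $\epsilon>1/k!$, and the exponent $k=n-c$ is optimal.

The theorem can also fail for small $m$. A rational normal curve passes through $n+3$ general points, so $\binom{n+2}{2}$ general points lie on a curve of degree $O(n^2)$. For large $n$ this is less than the degree $2^{n-1}$ of a complete intersection of quadrics.
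\end{exmple}

\begin{rmk}
We have not made the threshold for $m$ explicit, nor determined the bounded term in Theorem \ref{main}(1) when $X$ is not simply connected. The proof does not apply over fields of positive characteristic, since Lemma \ref{ks} uses generic smoothness.
\end{rmk}

\section{Optimal families and the Zariski decomposition}\label{sec curves}

We finish with arbitrary curve classes, so $k=1$ and $c=n-1$. We use two facts from \cite{LXconv}; see also \cite[Theorem 2.16]{LX}. First, $\widehat{\vol}$ is positive exactly on big classes. Second, if $\alpha=B^c+\gamma$ is a Zariski decomposition, then $B$ is the only big and nef class with $B^c\preceq\alpha$ and $B^n=\widehat{\vol}(\alpha)$.

\begin{proof}[Proof of Theorem \ref{curves}]
Corollary \ref{first}, applied to every very ample $H$, gives $\mob(\alpha)\le\widehat{\vol}(\alpha)$. The reverse inequality is part of \cite[Theorem 1.3]{LX}.

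Let $b_m$ be the mobility count of the $m$-th family and let $\epsilon>0$ be small. In this proof the constants in $O(\epsilon)$ depend only on $n$. For a very ample $H$, define $s$ by $s^cH^n=mH\cdot\alpha$. The class $m^{-1/c}sH$ does not depend on $m$. Since $B\cdot\alpha=B^n$, it tends to $B$ as the ray of $H$ tends to the ray of $B$. So we can fix $H$ such that this class is within $\epsilon$ of $B$ and $n!\,b_m\ge(1-\epsilon)s^nH^n$ for $m\gg0$.

Summing \eqref{irr} over the components shows that, for $m\gg0$, some component $Z$ has $\sigma\ge(1-2\epsilon)s$. By Lemma \ref{halphen} its degree is at least $(1-2\epsilon)^cs^cH^n$. Applying Corollary \ref{first} to the rest of the cycle, we see that $Z$ alone passes through $(1-O(\epsilon))b_m$ general points.

Put $\theta=\epsilon^{1/(2n)}$ and $j=\lfloor(1+\theta)s\rfloor$. Corollary \ref{second}, applied to $f^*\cO(jH)$, gives
\[
h^0(\cI_Z(j))\ge\big(c\theta^n-O(\epsilon)\big)s^nH^n/n!
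\]
for $m\gg0$. Since $j<2\sigma$, differentiation embeds $H^0(\cI_Z(j))$ in $H^0(N^*(j))$. If the image generated a subsheaf of rank less than $c$, Corollary \ref{second} would bound its dimension by $((c-1)\theta^n+O(\epsilon))s^nH^n/n!$. This is impossible for small $\epsilon$, as $\theta^n=\sqrt\epsilon$. So $Z$ is a generically reduced component of an intersection of $c$ members of $|jH|$, and $[Z]\preceq(jH)^c$ by (R6).

Now let $\epsilon$ tend to $0$ sufficiently slowly as $m\to\infty$. We obtain $Z_m$ and $L_m$ satisfying (2), with $m^{-1/c}L_m\to B$. Moreover $Z_m$ passes through $(1-o(1))b_m$ general points.

The classes $m^{-1}[Z_m]$ lie between $0$ and $\alpha$, so they are bounded. Let $\beta$ be a limit point. Then $\beta\preceq B^c$, and Corollary \ref{first}, applied to every very ample divisor, gives $\widehat{\vol}(\beta)\ge B^n$. So $\beta$ is big and $\widehat{\vol}(\beta)=\widehat{\vol}(\alpha)$. Its positive part $B_\beta^c$ satisfies $B_\beta^c\preceq\alpha$ and $B_\beta^n=\widehat{\vol}(\alpha)$, whence $B_\beta=B$. Thus $B^c\preceq\beta\preceq B^c$, and $\beta=B^c$.
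\end{proof}

\end{document}
```

The bibliography above is cut off at its last entry. Replace that entry and the two closing lines with the following.

```latex
\bibitem[Gre89]{Gre} M.~Green, \emph{Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann}, Lecture Notes in Math. \textbf{1389}, Springer, 1989.

\bibitem[Har68]{Har} R.~Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. \textbf{88} (1968).

\bibitem[HL10]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[Lan04]{Lan} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004).

\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Leh16]{Leh} B.~Lehmann, \emph{Volume-type functions for numerical cycle classes}, Duke Math. J. \textbf{165} (2016), arXiv:1601.03276.

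\bibitem[LX16a]{LXconv} B.~Lehmann and J.~Xiao, \emph{Convexity and Zariski decomposition structure}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem[LX16b]{LX} B.~Lehmann and J.~Xiao, \emph{Positivity functions for curves on algebraic varieties}, arXiv:1607.05337.

\bibitem[Per87]{Per} D.~Perrin, \emph{Courbes passant par $m$ points g\'en\'eraux de $\PP^3$}, M\'em. Soc. Math. France \textbf{28--29} (1987).

\bibitem[Sim92]{Sim} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem[Xia15]{Xiao} J.~Xiao, \emph{Characterizing volume via cone duality}, arXiv:1502.06450.

\end{thebibliography}
\end{document}
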